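\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\title[An inverse problem for the Vlasov--Maxwell system]{An inverse problem for the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a collisionless plasma on an unknown globally hyperbolic spacetime. Small electric currents are applied near a world line, and the electromagnetic field is recorded there. We prove that these measurements determine the metric, the field, and the charge-to-mass ratio and phase space distribution of every species in the causal diamond, provided the plasma occupies a dense subset of it. Cut points are allowed. In Minkowski space the density assumption is not needed.
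\end{abstract}

\maketitle

\section{Introduction}

A collisionless plasma on a spacetime $(M,g)$ is governed by the relativistic Vlasov--Maxwell system
\begin{align}
(X+rY_F)f_r&=0&&\text{on }\mathcal P,\quad r\in\mathcal R,\label{vlasov}\\
dF=0,\qquad \delta F&=\sum_{r\in\mathcal R}r\,N(f_r)+\bJ&&\text{on }M.\label{maxwell}
\end{align}
Here $(M,g)$ is smooth and globally hyperbolic, with signature $(-,+,+,+)$, and $\mathcal P$ is the bundle of future pointing unit time-like vectors $u$. The two-form $F$ is the electromagnetic field, $(\delta F)_\alpha=\nabla^\beta F_{\alpha\beta}$, and $\bJ$ is an external current. The finite set $\mathcal R\subset\mathbb R\setminus\{0\}$ lists the charge-to-mass ratios, and $f_r\geq0$ is the mass distribution of the species with ratio $r$. We put $f_r=0$ for $r\notin\mathcal R$. Finally, $X$ is the geodesic vector field and
\[
Y_F=F^\alpha{}_\beta u^\beta\frac{\partial}{\partial u^\alpha},\qquad N(f)(z)=\int_{\mathcal P_z}u\,f(z,u)\,du,
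\]
where $du$ is the hyperbolic volume. Vectors and covectors are identified by $g$. The field $Y_F$ is tangent to the fibers and preserves $du$, and $X$ preserves the natural volume of $\mathcal P$.

A \emph{background solution} is a smooth solution $(F,f)$ with $\bJ=0$ and compact momentum support. The latter means that each $\supp f_r$ is compact over compact subsets of $M$. No symmetry, smallness or equilibrium condition is imposed. We say that \emph{plasma is present} at $z$ if $f_r(z,\cdot)\not\equiv0$ for some $r$.

\subsection{Lorentzian structure}
We use the usual notation $\leq$, $\ll$, $J^\pm$, $I^\pm$ for the causal relations. A null geodesic segment is \emph{optimal} if its endpoints are not chronologically related. The following standard facts will be needed \cite{BEE}.
\begin{enumerate}
\item[(G1)] The relation $\leq$ is closed, and $J^+(K)\cap J^-(K')$ is compact when $K,K'$ are. A null geodesic leaves every compact set. Two different null geodesics have finitely many common points in a compact set.
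\item[(G2)] A causal curve whose endpoints are not chronologically related is an unbroken null geodesic.
\item[(G3)] If an optimal segment is shortened at one end, the new segment has no pair of conjugate points, and all null geodesic segments close to it are optimal.
\end{enumerate}

Let $\mu:[-1,1]\to M$ be a smooth future pointing time-like curve, and let $V$ be a relatively compact open neighborhood of it. Fix $-1<s_-<s_+<1$ and put
\[
p^\pm=\mu(s_\pm),\qquad \DD=I^+(p^-)\cap I^-(p^+).
\]
The causal diamond $\DD$ is open and connected. It contains every causal curve between two of its points.

\subsection{Well-posedness with small source}
Fix a background solution. Write $X_r=X+rY_F$ and $\square=d\delta+\delta d$. For a one-form $A$ and functions $\varphi=(\varphi_r)_r$ on $\mathcal P$, define
\[
P(A,\varphi)=\Big(\square A-\sum_r rN(\varphi_r),\ \big(X_r\varphi_r+rY_{dA}f_r\big)_r\Big).
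\]

\begin{proposition}\label{forward}
Let $\bJ\in C_0^\infty(V)$ satisfy $\delta\bJ=0$ and be small in $C^5$. Near $J^-(\overline V)$ there is a unique smooth solution $(F[\bJ],f[\bJ])$ of \eqref{vlasov}--\eqref{maxwell} that has compact momentum support and equals $(F,f)$ outside $J^+(\supp\bJ)$. It depends smoothly on any finite number of parameters in $\bJ$.
\end{proposition}

\begin{proof}
This is the usual local theory; see \cite{CB,Wollman}. We look for $F[\bJ]=F+dA$ and $f[\bJ]=f+\varphi$ with
\begin{equation}\label{reduced}
P(A,\varphi)=\big(\bJ,\ (-rY_{dA}\varphi_r)_r\big).
\end{equation}
Only a neighborhood of the compact set $J^+(\overline V)\cap J^-(\overline V)$ is involved. With respect to a Cauchy time function $t$, \eqref{reduced} is a wave equation coupled to transport equations. While $dA$ is bounded, the momentum support stays in a fixed compact set, and
\[
E=\|A\|_{H^6}+\|\partial_tA\|_{H^5}+\|\varphi\|_{H^5}
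\quad\text{satisfies}\quad E'\leq C(E+E^2+\|\bJ\|_{H^5}).
\]
Iteration and a continuity argument give a solution for small $\bJ$. Higher derivatives, including those in parameters, satisfy linear estimates of the same kind. The transport equations give $\delta N(\varphi_r)=0$, so $\square\delta A=0$ and hence $\delta A=0$. Thus \eqref{maxwell} holds. Uniqueness follows from the $L^2$ energy estimate for the difference of two solutions $(F,f)$.
\end{proof}

The measurements are described by the source-to-solution map
\[
L_V\bJ=F[\bJ]\big|_V.
\]
The observer neither injects nor detects particles.

\subsection{Main result and literature review}
Superscripts $(l)$, $l=1,2$, refer to two spacetimes with background solutions. The equality $L_V^{(1)}=L_V^{(2)}$ means that the maps agree on all conserved currents in $C_0^\infty(V)$ that are small enough in $C^5$.

\begin{theorem}\label{main}
Suppose that $(M^{(1)},g^{(1)})$ and $(M^{(2)},g^{(2)})$ both contain $V$, with the same metric and time orientation on $V$. Suppose that plasma is present on a dense subset of $\DD^{(l)}$ for $l=1,2$. If $L_V^{(1)}=L_V^{(2)}$, there is an isometry $\Psi:\DD^{(1)}\to\DD^{(2)}$, equal to the identity near $\mu((s_-,s_+))$, such that
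\[
\Psi^*F^{(2)}=F^{(1)},\qquad f_r^{(2)}\circ\Psi_*=f_r^{(1)}\quad\text{for every }r\neq0 .
\]
\end{theorem}

The sets $\mathcal R^{(l)}$ are not assumed to agree, and the distributions are not assumed known in $V$. The density assumption cannot be dropped. If an open subset of $\DD\setminus\overline V$ contains no plasma, a conformal change of $g$ with compact support in that subset leaves $L_V$ unchanged near $0$. This obstruction disappears when the metric is known.

\begin{theorem}\label{known}
Let two background solutions on the same spacetime satisfy $L_V^{(1)}=L_V^{(2)}$. Then $f_r^{(1)}=f_r^{(2)}$ over $\DD$ for every $r\neq0$, and $F^{(1)}=F^{(2)}$ at every point of $\DD$ where plasma is present. If the spacetime is Minkowski space and $\mu$ is a straight segment, then $F^{(1)}=F^{(2)}$ in all of $\DD$.
\end{theorem}

Measuring velocity distributions from a distance is a basic problem of plasma diagnostics. Four-wave mixing in plasmas has long been studied in physics \cite{SteelLam} and has been proposed for this purpose \cite{MSG}. To our knowledge, no uniqueness theorem from local field measurements was available for \eqref{vlasov}--\eqref{maxwell}, even in Minkowski space. Our results concern uniqueness only, and the sources do not perturb the metric: the Einstein equations are not part of the model.

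The use of nonlinear interactions to recover a spacetime goes back to Kurylev, Lassas and Uhlmann \cite{KLU}. It has been applied to the Einstein equations with scalar and electromagnetic fields \cite{KLOU,LUW}. Three-wave interactions were developed in \cite{CLOP,FLO}, and Gaussian beams were used in this setting in \cite{FO,HUZ}. In all these works the unknowns are finitely many functions on spacetime. Here each $f_r$ is an arbitrary solution of \eqref{vlasov}, a function of seven variables.

The closest result for kinetic equations is due to Balehowsky, Kujanp\"a\"a, Lassas and Liimatainen \cite{BKLL}. They inject particles into an empty spacetime, observe the light produced by their collisions, and determine the metric. Theorem \ref{main} needs no collisions and also recovers the unknown matter and field. Collision coefficients are recovered from boundary measurements of particles in \cite{LUY,LZ}. For the Vlasov--Poisson system, \cite{LLS} recovers a doping profile, and \cite{LB} studies the recovery of an external potential from the spatial density in analytic classes.

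Our starting point is the work of Uhlmann, Yi and Zhai \cite{UYZ} on the compressible Euler equations. There two pressure waves excite a mode that is carried by the fluid. Further waves scatter from this mode and reveal information about the flow that the sound cone does not contain. We apply this idea to a plasma, which has one such advective mode for every particle velocity.

\subsection{Outline of the proof}
Two light beams with covectors $\zeta_1,\zeta_2$ drive the particles through the transport operator, whose symbol is $(\zeta_1+\zeta_2)(u)$. A third beam scatters from the resulting disturbance and sends a signal back to $V$. In contrast with \cite{UYZ}, we avoid exact resonance, so the disturbance stays at the crossing point $q$. The advective modes then appear as poles of a kernel $\mathcal K(u)$, and the leading term of the signal is
\[
\int\mathcal K(u)\sum_r r^4f_r(q,u)\,du .
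\]
We compute $\mathcal K$ exactly. For nearly parallel incoming beams we show that this integral does not vanish, and that its values determine $\sum_r r^4f_r(q,\cdot)$.

Nonvanishing yields the earliest light observation sets, and hence the conformal class by \cite{KLU}. We then apply the second property to the perturbed states $f[\bJ]$. Differentiating in $\bJ$ produces all the sums $\sum_r r^{4+m}f_r$. They separate the species and fix the conformal factor. The response of the particle current to one more beam determines $F$.

\subsection{Organization of the paper}
Section \ref{sec:lin} contains the multilinearization, and Section \ref{sec:beams} the construction of Gaussian beams. Their interaction is computed in Section \ref{sec:int}. The conformal structure is found in Section \ref{sec:conf}, and both theorems are proved in Section \ref{sec:final}.

\section{Multilinearization}\label{sec:lin}

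Let $G_0,\dots,G_3$ be two-forms in $C_0^\infty(V)$, and take the conserved current $\bJ=\sum_{j=1}^3\epsilon_j\delta G_j$. Subscripts $j$, $ij$, $123$ denote derivatives in the corresponding $\epsilon$'s at $0$. We omit the species index on $\varphi$. From \eqref{reduced},
\begin{align}
P(A_j,\varphi_j)&=(\delta G_j,0),\label{lin1}\\
P(A_{ij},\varphi_{ij})&=\big(0,\,-r(Y_{dA_i}\varphi_j+Y_{dA_j}\varphi_i)\big),\label{lin2}\\
P(A_{123},\varphi_{123})&=(0,S),\qquad S_r=-r\sum_{k=1}^3\big(Y_{dA_k}\varphi_{ij}+Y_{dA_{ij}}\varphi_k\big).\label{lin3}
\end{align}
Here and below $\{i,j,k\}=\{1,2,3\}$. All these solutions vanish in the past, and the $\varphi$'s are supported in $\supp f_r$. On compact sets, the linear energy estimate bounds every derivative of such a solution by finitely many derivatives of its source.

The map $L_V$ determines
\begin{equation}\label{data}
\mathcal I=\int_M\langle G_0,dA_{123}\rangle=\int_M\langle\delta G_0,A_{123}\rangle .
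\end{equation}
We extend this expression multilinearly to complex $G_j$. To evaluate it we use the transpose
\[
P^t(B,\psi)=\Big(\square B+\delta Q(\psi),\ \big(-X_r\psi_r-rB(u)\big)_r\Big),
\]
where the two-form $Q(\psi)$ is defined by $\langle Q(\psi),H\rangle=\sum_r r\int\psi_rY_Hf_r\,du$.

We may also linearize at a fixed small current $\bJ$. The equations are the same, with $(F,f)$ replaced by $(F[\bJ],f[\bJ])$, and \eqref{data} is still determined by $L_V$. Sections \ref{sec:beams} and \ref{sec:int} apply to these states as well.

\section{High frequency analysis of linear waves}\label{sec:beams}

\subsection{Preliminaries}
Let $Z$ be a null geodesic or a point. A \emph{phase} at $Z$ is a smooth complex function $\phi$ near $Z$ such that $\phi|_Z=0$, the covector $\zeta=d\phi|_Z$ is real, and locally $\operatorname{Im}\phi\geq c\operatorname{dist}(\cdot,Z)^2$ with $c>0$. A \emph{packet of order $m$} is a family
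\[
e^{\ii\phi/h}b_h,\qquad b_h\sim\sum_{k\geq m}h^kb_k,\qquad h\to0 .
\]
Its amplitudes are forms on $M$ or functions on $\mathcal P$, supported over a small neighborhood of $Z$. We call $b_m|_Z$ its leading amplitude. The sign $\equiv$ means equality up to $O(h^\infty)$ in $C^\infty$ on the compact set under consideration. A packet whose amplitudes vanish to infinite order on $Z$ is $\equiv0$.

Suppose that $\zeta(u)\neq0$ on $\supp f_r$ over $Z$. This is automatic when $\zeta$ is null. We have
\[
X_r(e^{\ii\phi/h}b)=e^{\ii\phi/h}\big(\ii h^{-1}d\phi(u)\,b+X_rb\big).
\]
A formal Neumann series therefore gives an operator $R_r$ on packets, for $u$ near $\supp f_r$, with $X_rR_rS\equiv S$. It is local, raises the order by one, and multiplies the leading amplitude by $(\ii\zeta(u))^{-1}$. Hence
\[
\Pi A=-\sum_r r^2N(R_rY_{dA}f_r)
\]
is local and does not lower the order. The equation $P(A,\varphi)\equiv(\bJ,S)$ holds if
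\begin{equation}\label{elim}
\varphi_r=R_r(S_r-rY_{dA}f_r),\qquad \square A-\Pi A\equiv\bJ+\sum_r rN(R_rS_r).
\end{equation}

\subsection{Construction of Gaussian beams}

\begin{lemma}\label{beam}
Let $\gamma$ be a null geodesic and $\zeta\neq0$ a parallel tangent covector along it, of either time orientation. Let $x\in V$ and $q\neq x$ lie on $\gamma$, and let $n\in T_q^*M$ satisfy $g(n,\zeta)=0$. There is a two-form $G=e^{\ii\phi/h}G'$, supported arbitrarily close to $x$, with the following properties. Here $\phi$ is a phase at $\gamma$ with $d\phi|_\gamma=\zeta$.
\begin{enumerate}
\item If $x\leq q$, the solution of $P(A,\varphi)=(\delta G,0)$ is $\equiv$ a packet of order $0$ that vanishes on $\gamma$ before $\supp G$. Its leading amplitudes are
\[
a\quad\text{and}\quad -r\,\zeta(u)^{-1}Y_{\zeta\wedge a}f_r,\qquad\text{with }a(q)=n .
\]
\item If $q\leq x$, there are packets $B$ of order $0$ and $\psi_r$ of order $1$ that vanish on $\gamma$ after $\supp G$ and satisfy $P^t(B,\psi)\equiv(\delta G,0)$ for $u$ near $\supp f_r$. Their leading amplitudes are $a$ and $\ii r\,a(u)/\zeta(u)$, with $a(q)=n$.
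\item For any other spacetime containing $(V,g|_V)$, and any background solution on it, the same $G$ gives packets of the same form along the geodesic with the same data at $x$. If the two metrics are conformal near the segment between $x$ and $q$, the phases can be taken equal there, and the two values of $a(q)$ differ by a multiple of $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The standard Gaussian beam construction \cite{Ralston} gives a phase for which $g(d\phi,d\phi)$ vanishes to infinite order on $\gamma$. It can be continued along $\gamma$ from its germ at $x$. The source $\delta G$ has order $-1$. Since $\Pi$ does not lower the order, it does not enter the leading part of \eqref{elim}, which is
\begin{equation}\label{transport}
2\nabla_\zeta a+(\nabla^\alpha\partial_\alpha\phi)\,a=-G'(\cdot,\zeta)\quad\text{on }\gamma .
\end{equation}
The right side can be any covector orthogonal to $\zeta$, and the homogeneous equation preserves this orthogonality. So we can choose $G'$ to obtain $a(q)=n$.

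The transversal Taylor coefficients of all amplitudes satisfy linear differential equations along $\gamma$, whose sources involve coefficients already found. We solve them with zero data before $\supp G$ and sum by Borel's lemma. The energy estimate shows that the exact solution is $\equiv$ the resulting packet. This proves (1).

For (2), put $\psi_r=-rR_r(B(u))$. The map $B\mapsto\delta Q(\psi)$ is again local and does not lower the order, so the same construction works backward along $\gamma$.

For (3), the choice of $G$ used the background in no way, and the construction of the packet for a given $G$ works for every metric that agrees with $g$ near $x$. The eikonal equation is conformally invariant. Replace $g$ by $\lambda^2g$, keeping the covectors $\zeta$ and $a$ fixed, with $g(a,\zeta)=0$. Then $\lambda^2$ times the new left side of \eqref{transport} equals the old one plus $2g(a,d\log\lambda)\zeta$. Thus $a$ is unchanged modulo $\zeta$.
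\end{proof}

\section{Nonlinear interactions of Gaussian beams}\label{sec:int}

Take $G_1,G_2,G_3$ as in Lemma \ref{beam}(1) and $G_0$ as in Lemma \ref{beam}(2). Let $\gamma_j$ be the half-geodesics that carry the four packets, and let $\phi_j,\zeta_j,a_j$ be their phases, covectors and amplitudes. Write
\[
\omega_j=\zeta_j(u),\qquad Y_j=Y_{\zeta_j\wedge a_j}.
\]
Let $K_{\rm in}\subset V$ be a compact neighborhood of the supports of $G_1,G_2,G_3$, and $K_{\rm out}\subset V$ one of $\supp G_0$. Only the compact set $\mathcal C=J^+(K_{\rm in})\cap J^-(K_{\rm out})$ influences $\mathcal I$. We impose the following nonresonance condition.
\begin{enumerate}
\item[(NR)] The geodesics $\gamma_1,\gamma_2,\gamma_3$ are distinct. At every point of $\mathcal C$ where two of them, $\gamma_i$ and $\gamma_j$, meet, $\omega_i+\omega_j\neq0$ on $\supp f_r$ for all $r$.
\end{enumerate}

\subsection{Nonlinear interaction of two waves}

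\begin{lemma}\label{two}
Under \textup{(NR)}, $(A_{ij},\varphi_{ij})$ is $\equiv$ a finite sum of packets in $\mathcal C$, one at each point of $\gamma_i\cap\gamma_j\cap\mathcal C$, with phase $\phi_i+\phi_j$. The packet for $A_{ij}$ has order $2$. The packet for $\varphi_{ij}$ has order $0$ and leading amplitude
\[
r^2(\omega_i+\omega_j)^{-1}\big(Y_i\,\omega_j^{-1}Y_j+Y_j\,\omega_i^{-1}Y_i\big)f_r .
\]
\end{lemma}

\begin{proof}
The source in \eqref{lin2} is $\equiv0$ away from $\gamma_i\cap\gamma_j$. At each intersection point it is a packet of order $-1$, with leading amplitude $\ii r^2(Y_i\omega_j^{-1}Y_j+Y_j\omega_i^{-1}Y_i)f_r$. By (NR), the operators $R_r$ are defined for its phase. The null covectors $\zeta_i,\zeta_j$ are not parallel, so $g(\zeta_i+\zeta_j,\zeta_i+\zeta_j)\neq0$. The second equation in \eqref{elim} is therefore solved by successive division, and its solution has order $2$. The first equation then gives the stated amplitude. These packets are supported near the intersection points, so they vanish in the past. The energy estimate identifies their sum with the exact solution.
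\end{proof}

\subsection{Nonlinear interaction of three waves}

\begin{proposition}\label{three}
Assume \textup{(NR)}. If the four curves $\gamma_j$ have no common point, then $\mathcal I=O(h^\infty)$. If they have exactly one common point $q$, and $\zeta_0+\zeta_1+\zeta_2+\zeta_3=0$ at $q$, then
\begin{equation}\label{asym}
\mathcal I=Ch^2\int_{\mathcal P_q}\mathcal K(u)\sum_r r^4f_r(q,u)\,du+O(h^3),
\end{equation}
where, summing over the six permutations of $(1,2,3)$,
\begin{equation}\label{Kdef}
\mathcal K=-\sum_{(i,j,k)}Y_i\,\omega_i^{-1}\,Y_j\,(\omega_i+\omega_j)^{-1}\,Y_k\Big(\frac{a_0(u)}{\omega_0}\Big).
\end{equation}
The constant $C\neq0$ depends only on the phases and on the volume form at $q$, and it is proportional to the latter.
\end{proposition}

\begin{proof}
Pair \eqref{lin3} with the packet $(B,\psi)$ of Lemma \ref{beam}(2). The solution $(A_{123},\varphi_{123})$ grows at most polynomially in $1/h$, so
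\[
\mathcal I=\sum_r\int_{\mathcal P}\psi_rS_r+O(h^\infty).
\]
By Lemma \ref{two}, the integrand is $\equiv0$ away from the common points of the four curves. This proves the first assertion.

Near $q$ the integrand is a packet of order $0$ with phase $\Theta=\sum_{j=0}^3\phi_j$. The terms containing $dA_{ij}$ have order $2$ and do not affect the leading amplitude, which is
\[
r^4\,\frac{a_0(u)}{\omega_0}\sum_{(i,j,k)}Y_k\,(\omega_i+\omega_j)^{-1}\,Y_j\,\omega_i^{-1}\,Y_if_r .
\]
Three integrations by parts in $u$ give \eqref{Kdef}. Finally $\Theta(q)=0$, $d\Theta(q)=0$ and $\operatorname{Im}\Theta''(q)>0$. Stationary phase in four dimensions \cite[Theorem 7.7.5]{Hormander} gives \eqref{asym}.
\end{proof}

The kernel $\mathcal K$ is linear in each $a_j$ and is unchanged when a multiple of $\zeta_j$ is added to $a_j$.

\subsection{Computation of the kernel}
The four covectors at $q$ span at most three dimensions. We polarize all the beams in the orthogonal direction.

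\begin{lemma}\label{kernel}
Let $\sum_{j=0}^3\zeta_j=0$, and let $a_0=\dots=a_3=n$, where $g(n,n)=1$ and $g(n,\zeta_j)=0$ for all $j$. Put $w=n(u)$, $c_k=g(\zeta_0,\zeta_k)$ and $\varpi_k=\omega_0+\omega_k$. Then
\begin{equation}\label{K}
\mathcal K=-2\sum_{k=1}^3\frac{c_k}{\varpi_k^2}\Big(1+\frac{c_kw^2}{\omega_0\omega_k}\Big)\Big(1+\frac{c_kw^2}{\omega_i\omega_j}\Big).
\end{equation}
\end{lemma}

Each term consists of two ponderomotive factors joined by the response $c_k/\varpi_k^2$ of a free particle. This structure is familiar from the theory of stimulated scattering in plasmas \cite{Drake}.

\begin{proof}
Let $D_j$ be the derivation on functions of $\omega_1,\omega_2,\omega_3$ given by $D_j\omega_m=g(\zeta_j,\zeta_m)$. Since $(\zeta_j\wedge n)u=w\zeta_j-\omega_jn$, we have $Y_j=wD_j-\omega_j\partial_w$ on functions of $w$ and the $\omega$'s. The relation $\sum\zeta_j=0$ gives $c_1+c_2+c_3=0$, $\omega_i+\omega_j=-\varpi_k$, and
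\[
D_i\omega_i=0,\qquad D_i\omega_j=c_k,\qquad D_i\omega_0=c_i,\qquad D_i\varpi_k=-c_k .
\]
The first operator in \eqref{Kdef} gives
\[
\frac{Y_k(w/\omega_0)}{\omega_i+\omega_j}=\alpha_k+w^2\beta_k,\qquad
\alpha_k=\frac1{\omega_0}-\frac1{\varpi_k},\quad \beta_k=\frac{c_k}{\omega_0^2\varpi_k}.
\]
Applying the other two, we get $\mathcal K=\mathcal K_0+w^2\mathcal K_2+w^4\mathcal K_4$ with
\begin{align*}
\mathcal K_0&=\sum_{(i,j,k)}\big(D_j\alpha_k-2\omega_j\beta_k\big),\qquad
\mathcal K_4=-\sum_{(i,j,k)}\frac{D_iD_j\beta_k}{\omega_i},\\
\mathcal K_2&=-\sum_{(i,j,k)}\Big(\frac{D_iD_j\alpha_k-2c_k\beta_k+2\varpi_kD_i\beta_k}{\omega_i}-D_i\beta_k\Big).
\end{align*}
In $\mathcal K_2$ we have substituted $\omega_j=-\varpi_k-\omega_i$ and used the symmetry of the sum in $i,j$. Set
\[
E_k=\frac{\varpi_k+\omega_0}{\omega_0^3\varpi_k^2}=\frac1{\omega_k}\Big(\frac1{\omega_0^3}-\frac1{\omega_0\varpi_k^2}\Big).
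\]
Differentiation gives
\begin{gather*}
D_j\alpha_k=-\frac{c_j}{\omega_0^2}-\frac{c_k}{\varpi_k^2},\qquad (D_i+D_j)\beta_k=2c_k^2E_k,\\
D_iD_j\alpha_k-2c_k\beta_k+2\varpi_kD_i\beta_k=\frac{2c_ic_j-4c_ic_k}{\omega_0^3}-\frac{2c_k^2}{\varpi_k^3},\\
D_iD_j\beta_k=\frac1{\varpi_k}\Big(\frac{6c_1c_2c_3}{\omega_0^4}+2c_k^3E_k\Big).
\end{gather*}
We now use $\omega_i^{-1}+\omega_j^{-1}=-\varpi_k/(\omega_i\omega_j)$, $\sum_kc_k=0$, $\sum_kc_k^3=3c_1c_2c_3$ and $\sum_k\omega_k=-\omega_0$. We obtain
\begin{align*}
\mathcal K_0&=\sum_k\Big(\frac{3c_k}{\omega_0^2}-\frac{2c_k}{\varpi_k^2}\Big)=-2\sum_k\frac{c_k}{\varpi_k^2},\\
\mathcal K_2&=-\sum_k2c_k^2\Big(\frac1{\omega_k\omega_0^3}+\frac1{\varpi_k^2\omega_i\omega_j}-E_k\Big)
=-2\sum_k\frac{c_k^2}{\varpi_k^2}\Big(\frac1{\omega_i\omega_j}+\frac1{\omega_0\omega_k}\Big),\\
\mathcal K_4&=\frac1{\omega_1\omega_2\omega_3}\sum_k\omega_k\Big(\frac{6c_1c_2c_3}{\omega_0^4}+2c_k^3E_k\Big)
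=-\frac2{\omega_0\omega_1\omega_2\omega_3}\sum_k\frac{c_k^3}{\varpi_k^2}.
\end{align*}
These are the coefficients of \eqref{K}.
\end{proof}

\subsection{Nearly parallel beams}
Seen from $q$, the set $V$ may subtend a very small angle. As in \cite{CLOP,UYZ}, we therefore use nearly parallel incoming beams.

Let $\theta,\bar\theta$ be future pointing null vectors at $q$ with $g(\theta,\bar\theta)=-1$. They will be the incoming and the outgoing direction. Let $(e,n)$ be an orthonormal basis of $\{\theta,\bar\theta\}^\perp$, and put
\[
\theta(\varsigma)=\theta+\varsigma e+\tfrac12\varsigma^2\bar\theta .
\]
This vector is null. For distinct nonzero $\varsigma_1,\varsigma_2$ define
\begin{equation}\label{config}
\zeta_1=\kappa_1\theta(\varsigma_1),\qquad \zeta_2=\kappa_2\theta(\varsigma_2),\qquad \zeta_3=\theta,\qquad \zeta_0=-t\bar\theta,
\end{equation}
where
\[
\kappa_1=\frac{\varsigma_2}{\varsigma_1-\varsigma_2},\qquad \kappa_2=\frac{-\varsigma_1}{\varsigma_1-\varsigma_2},\qquad \kappa_3=1,\qquad t=\frac{\varsigma_1\varsigma_2}2 .
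\]
Then $\sum\zeta_j=0$ and $c_k=t\kappa_k$. We always take $a_j=n$ at $q$.

Write $\rho=-g(\theta,u)>0$ and $\bar\rho=-g(\bar\theta,u)>0$. Then $\omega_3=-\rho$ and $\omega_0=t\bar\rho$. The equation $g(u,u)=-1$ reads $2\rho\bar\rho=1+e(u)^2+n(u)^2$, and so
\begin{equation}\label{trace}
\Big(1-\frac{n(u)^2}{\rho\bar\rho}\Big)+\Big(1-\frac{e(u)^2}{\rho\bar\rho}\Big)=\frac1{\rho\bar\rho}.
\end{equation}

\begin{lemma}\label{nonzero}
Let $\nu\in C_0^\infty(\mathcal P_q)$ be nonnegative and not identically zero. Take $\varsigma_1=-\varsigma_2=\varsigma$. For all but finitely many $e$, we have $\int\mathcal K\nu\,du\neq0$ whenever $\varsigma>0$ is sufficiently small.
\end{lemma}

\begin{proof}
Here $(\kappa_1,\kappa_2,\kappa_3)=(-\frac12,-\frac12,1)$, so $\sum_k\kappa_k^{-1}=-3$. As $\varsigma\to0$, both $\omega_k$ and $\varpi_k$ tend to $-\kappa_k\rho$. By \eqref{K},
\[
\frac1t\int\mathcal K\nu\,du\longrightarrow 6\int\Big(1-\frac{n(u)^2}{\rho\bar\rho}\Big)\frac{\nu}{\rho^2}\,du .
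\]
The limit is the restriction of a quadratic form in $n$ to the unit circle. Its trace is positive by \eqref{trace}, so it has finitely many zeros on that circle.
\end{proof}

\begin{lemma}\label{inj}
Let $\nu\in C_0^\infty(\mathcal P_q)$ and fix $\theta$. Suppose that, for every $\bar\theta$ in a nonempty open set of null directions and every $(e,n)$, we have $\int\mathcal K\nu\,du=0$ whenever $\varsigma_1>0$ is sufficiently small and $\varsigma_2\neq\varsigma_1$ is sufficiently close to $\varsigma_1$. Then $\nu=0$.
\end{lemma}

\begin{proof}
Let $\varsigma_2\to\varsigma_1$, so that $|\kappa_1|,|\kappa_2|\to\infty$. The terms $k=1,2$ of \eqref{K} are $O(|\kappa_1|^{-1})$, and $c_3/(\omega_1\omega_2)\to0$. Uniformly on $\supp\nu$,
\[
\mathcal K\longrightarrow-\frac{2t}{(\rho-t\bar\rho)^2}\Big(1-\frac{n(u)^2}{\rho\bar\rho}\Big),\qquad t=\frac{\varsigma_1^2}2 .
\]
Add the same limit with $e$ and $n$ exchanged. By \eqref{trace},
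\[
\int\frac{\nu\,du}{\rho\bar\rho\,(\rho-t\bar\rho)^2}=0\qquad\text{for small }t>0 .
\]
Expanding in $t$, we find
\begin{equation}\label{moments}
\int(\bar\rho/\rho)^m\rho^{-4}\nu\,du=0,\qquad m=0,1,2,\dots
\end{equation}

Fix one admissible $\bar\theta$ and one basis $(e,n)$. On $\mathcal P_q$ use the global coordinates
\[
\xi=\rho^{-1}(e(u),n(u))\in\mathbb R^2,\qquad \varrho=\rho^{-1}>0,
\]
and write $\rho^{-4}\nu\,du=\tilde\nu\,d\xi\,d\varrho$. For small $b\in\operatorname{span}(e,n)$, the null vector $\bar\theta+b+\frac12|b|^2\theta$ is also admissible. Its ratio $\bar\rho/\rho$ equals $\frac12(\varrho^2+|\xi-b|^2)$. So \eqref{moments} gives
\[
\int(\varrho^2+|\xi-b|^2)^m\,\tilde\nu\,d\xi\,d\varrho=0 .
\]
This is a polynomial identity in $b$, so it holds for all $b\in\mathbb R^2$.

What remains is the classical uniqueness for spherical means centered on a plane. Since $\tilde\nu$ has compact support, we may sum the exponential series to get
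\[
\int e^{-\tau|\xi-b|^2}e^{-\tau\varrho^2}\tilde\nu\,d\xi\,d\varrho=0,\qquad \tau>0 .
\]
Convolution with a Gaussian is injective, so $\int e^{-\tau\varrho^2}\tilde\nu(\xi,\varrho)\,d\varrho=0$ for all $\xi$ and $\tau$. Injectivity of the Laplace transform gives $\tilde\nu=0$.
\end{proof}

\section{Determination of the conformal structure}\label{sec:conf}

In this section we assume the hypotheses of Theorem \ref{main}. Choose a tubular neighborhood $U\subset V$ of $\mu([-1,1])$, foliated by time-like curves $\mu_v$. Here $v$ ranges over a small ball in $\mathbb R^3$, and $\mu_0$ extends $\mu$. We take the ball so small that $\mu_v(-1)\ll p^-$ and $p^+\ll\mu_v(1)$ within $V$. For $q\in\DD$, let
\[
T_v(q)=\min\{s:\ q\leq\mu_v(s)\}.
\]
This function is continuous in $(v,q)$; see \cite[Section 2]{KLU}.

The \emph{earliest light observation set} $\mathcal E_U(q)$ consists of the points of $U$ on the future light cone of $q$ that cannot be reached from another such point by a future pointing time-like path in $U$. It is the set of the points $\mu_v(T_v(q))$. We use the following form of \cite[Theorem 1.2]{KLU}.

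\begin{theorem}[Kurylev--Lassas--Uhlmann]\label{klu}
Let two globally hyperbolic spacetimes of dimension at least three contain a common neighborhood $U$ of $\mu([-1,1])$, on which their metrics agree. Let $W^{(l)}$ be relatively compact open sets with closure in $J^-(p^+)\setminus I^-(p^-)$. If the families $\{\mathcal E^{(l)}_U(q):q\in W^{(l)}\}$ coincide for $l=1,2$, there is a conformal diffeomorphism $\Psi:W^{(1)}\to W^{(2)}$ that is the identity on $W^{(1)}\cap U$.
\end{theorem}

We need a way to match points of the two spacetimes along a light ray. Let $x\in U$ belong to $I^+(p^-)$ in both spacetimes, and let $\gamma^{(1)},\gamma^{(2)}$ be null geodesics with the same direction at $x$. Nearby null geodesics are parametrized by their position and direction on a small space-like hypersurface through $x$. They form a five-dimensional manifold $\mathcal N$, which is the same for both spacetimes.

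For $z\in\gamma^{(l)}$, the nearby null geodesics through $z$ form a surface in $\mathcal N$. Let $\mathcal L_z^{(l)}$ be its tangent plane at $\gamma^{(l)}$. This plane depends continuously on $z$, and $\mathcal L_x^{(1)}=\mathcal L_x^{(2)}$. Two different points of $\gamma^{(l)}$ with the same plane are conjugate. We call a point $q$ after $x$ a \emph{first point} if $\mathcal L_z^{(l)}\neq\mathcal L_q^{(l)}$ for all $z$ in the segment $[x,q)$.

\begin{lemma}\label{compare}
Let $q\in\DD^{(1)}$ be a first point on $\gamma^{(1)}$. There is a first point $q'\in\DD^{(2)}$ on $\gamma^{(2)}$ such that
\[
\mathcal L^{(2)}_{q'}=\mathcal L_q^{(1)},\qquad T_v^{(2)}(q')\leq T_v^{(1)}(q)\quad\text{for all }v .
\]
\end{lemma}

\begin{proof}
Write $\mathcal L=\mathcal L_q^{(1)}$. It suffices to show that, for a dense set of $v$, there is a point $z$ on $\gamma^{(2)}$ after $x$ with
\begin{equation}\label{goal}
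\mathcal L^{(2)}_z=\mathcal L,\qquad z\leq\mu_v\big(T_v^{(1)}(q)\big).
\end{equation}
Indeed, $\mathcal L\neq\mathcal L_x^{(2)}$, so there is then a first point $q'$ with plane $\mathcal L$. It satisfies \eqref{goal} for a dense set of $v$, and hence for all $v$ by (G1). The case $v=0$ gives $p^-\ll x\leq q'\ll p^+$.

Suppose first that plasma is present at $q$. For almost every $v$, the curve $\mu_v$ meets neither $\gamma^{(1)}$ nor $\gamma^{(2)}$. Fix such a $v$ and let $y=\mu_v(T^{(1)}_v(q))$. Let $\gamma_0^{(1)}$ be a null geodesic that is optimal from $q$ to $y$, and let $\gamma_0^{(2)}$ be the null geodesic of $M^{(2)}$ with the same direction at $y$. Then $\gamma_0^{(l)}\neq\gamma^{(l)}$ for $l=1,2$.

Let $\theta$ and $\bar\theta$ be tangent at $q$ to $\gamma^{(1)}$ and $\gamma_0^{(1)}$. Use the configuration \eqref{config} with $\varsigma_1=-\varsigma_2=\varsigma$. Place the sources in a fixed small set $K_{\rm in}$ around a point of $\gamma^{(1)}$ just after $x$. Place the receiver in a fixed small set $K_{\rm out}$ around a point of $\gamma_0^{(1)}$ just before $y$. The same forms $G_j$ are used in both spacetimes.

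The third beam follows $\gamma^{(l)}$. The first beam follows a geodesic $\gamma_{\varsigma,e}\in\mathcal N$ that tends to $\gamma^{(l)}$ as $\varsigma\to0$. The map $e\mapsto\partial_\varsigma\gamma_{\varsigma,e}|_{\varsigma=0}$ is the restriction of a linear isomorphism from $\{\theta,\bar\theta\}^\perp$ onto $\mathcal L$. If $\gamma_{\varsigma,e}$ passes through a fixed point $z\in\gamma^{(l)}$ for a sequence $\varsigma\to0$, then
\begin{equation}\label{tangent}
\partial_\varsigma\gamma_{\varsigma,e}|_{\varsigma=0}\in\mathcal L^{(l)}_z .
\end{equation}

Condition (NR) holds in both spacetimes for small $\varsigma$. To see this, note that on the compact set $\mathcal C^{(l)}$ the covectors $\zeta_j$ converge uniformly to $\kappa_j\zeta$, where $\zeta$ is the covector of the third beam. At any intersection point, $\zeta_i+\zeta_j$ is therefore close to $(\kappa_i+\kappa_j)\zeta$. This null covector is nonzero, so it vanishes on no time-like vector. The claim follows because the momentum support is compact.

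In $M^{(1)}$, any common point of the four beams lies in a finite subset of $\gamma^{(1)}\cap\gamma_0^{(1)}$ that does not depend on $\varsigma$. No such point comes after $q$, by (G2) and the optimality of $\gamma_0^{(1)}$. For each such point $z$ before $q$, the space $\mathcal L_z^{(1)}\cap\mathcal L$ has dimension at most one, because $q$ is a first point. By \eqref{tangent}, for all but finitely many $e$ the only common point is $q$ when $\varsigma$ is small. Proposition \ref{three} and Lemma \ref{nonzero}, applied to $\nu=\sum_r r^4f^{(1)}_r(q,\cdot)$, now show that $\mathcal I$ is not $O(h^\infty)$. This holds for all but finitely many $e$ and all small $\varsigma$.

The quantity $\mathcal I$ is the same in $M^{(2)}$. By Proposition \ref{three}, the four beams have a common point there too. It lies in the finite set $\gamma^{(2)}\cap\gamma_0^{(2)}\cap\mathcal C^{(2)}$, after $x$ and before $y$. So for each of infinitely many $e$, some point $z$ of this set satisfies \eqref{tangent}. Two linearly independent vectors $e$ must give the same $z$. For that point $\mathcal L_z^{(2)}=\mathcal L$ and $z\leq y$, which is \eqref{goal}.

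Now let $q$ be arbitrary. Choose points $q_m\to q$ where plasma is present, and null geodesics through $q_m$ that converge to $\gamma^{(1)}$, with initial points $x_m\to x$. For large $m$, $q_m$ is a first point on its geodesic. Otherwise there would be earlier points with the same plane. They would have to converge to $q$, since $q$ is a first point, and conjugate points cannot be arbitrarily close to each other.

The case already treated gives points $q_m'\in\DD^{(2)}$. By (G1), a subsequence converges to a point $z$ of $\gamma^{(2)}$. Continuity of the planes and of $T_v^{(1)}$ shows that $z$ satisfies \eqref{goal} for all $v$.
\end{proof}

\begin{proposition}\label{conformal}
There is a conformal diffeomorphism $\Psi:\DD^{(1)}\to\DD^{(2)}$ that is the identity on $U\cap\DD^{(1)}$.
\end{proposition}

\begin{proof}
Let $q\in\DD^{(1)}$. If $q\notin\mu$, there is an optimal null geodesic from a point $\mu(s)$, $s>s_-$, to $q$. Take $x$ on it just after $\mu(s)$. If $q\in\mu$, take $x$ on a short null segment ending at $q$. In both cases $x\in I^+(p^-)$ in both spacetimes, and $q$ is a first point by (G3).

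Lemma \ref{compare} gives $q'\in\DD^{(2)}$ with $T^{(2)}_v(q')\leq T^{(1)}_v(q)$. Apply the lemma to $q'$, with the two spacetimes exchanged. The only first point on $\gamma^{(1)}$ with plane $\mathcal L^{(2)}_{q'}$ is $q$, so we get the reverse inequality. Hence $\mathcal E_U^{(1)}(q)=\mathcal E_U^{(2)}(q')$. By symmetry the two families of earliest light observation sets coincide, and Theorem \ref{klu} applies.
\end{proof}

\section{Recovery of the background solution}\label{sec:final}

In the setting of Theorem \ref{main}, we use $\Psi$ to identify the two diamonds with one set $\DD$. Then
\[
g^{(1)}=g,\qquad g^{(2)}=\lambda^2g,\qquad \lambda>0,\qquad \lambda=1\ \text{ on }U_0:=U\cap\DD .
\]
We identify the two bundles $\mathcal P$ by $u\mapsto\lambda^{-1}u$, which preserves $du$. In the setting of Theorem \ref{known}, we take $\lambda=1$ and $U_0=V\cap\DD$.

Let $\mathcal S$ be the set of conserved currents in $C_0^\infty(U_0)$ that lie in an open $C^5$ ball about $0$ on which the two measurement maps agree. If $\bJ\in\mathcal S$ and $G\in C_0^\infty(U_0)$ is a real two-form, then $\bJ+\epsilon\,\delta G\in\mathcal S$ for small $\epsilon$.

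\subsection{Recovery of the weighted distributions}

\begin{proposition}\label{sums}
For every $\bJ\in\mathcal S$ and every integer $m\geq0$,
\begin{equation}\label{allmoments}
\sum_r r^{4+m}f_r^{(1)}[\bJ]=\lambda^{-m}\sum_r r^{4+m}f_r^{(2)}[\bJ]\qquad\text{over }\DD .
\end{equation}
\end{proposition}

\begin{proof}
We begin with $m=0$ and linearize at $\bJ$. By continuity it is enough to consider $q\in\DD\setminus\mu$. There are optimal null geodesics from $\mu\cap\DD$ to $q$ and from $q$ to $\mu\cap\DD$. Shorten both slightly inside $U_0$, at the ends away from $q$. By (G3), all nearby geodesics through $q$ are optimal between $q$ and $U_0$. Let $\theta$ be the incoming direction, and let $\bar\theta$ range over an open set of nearby outgoing directions that are not parallel to $\theta$.

Fix $\bar\theta$ and $(e,n)$. Use \eqref{config} with $\varsigma_1$ small and $\varsigma_2$ close to $\varsigma_1$. Take $K_{\rm in},K_{\rm out}\subset U_0$ small, around interior points of the optimal segments. Then $\mathcal C\subset\DD$ is the same set for both metrics.

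We claim that two incoming beams meet in $\mathcal C$ only at $q$. They cannot meet before $q$, by (G2). Let $y$ be the point of the outgoing segment around which $K_{\rm out}$ is placed. By (G2) again, the geodesic with direction $\theta$ leaves $J^-(y)$ immediately after $q$. So when $K_{\rm out}$ and $\varsigma_1$ are small, the parts of the incoming beams in $\mathcal C$ after $q$ lie in a convex neighborhood of $q$. Distinct geodesics through $q$ do not meet again there, which proves the claim.

At $q$ we have
\[
\omega_i+\omega_j=-\varpi_k=\kappa_k\big(-g(\theta(\varsigma_k),u)\big)-t\bar\rho,\qquad \varsigma_3:=0 .
\]
Since $|\kappa_k|\geq1$ and $t$ is small, this does not vanish on either momentum support. Thus (NR) holds, and \eqref{asym} applies to both solutions.

By Lemma \ref{beam}(3), the phases are the same in both cases, and so are the amplitudes $a_j=n$ modulo $\zeta_j$. Passing from $g$ to $\lambda^2g$ multiplies $c_k$ by $\lambda^{-2}$ and $\omega_j$ by $\lambda^{-1}$. The unit covector becomes $\lambda n$, and $w$ is unchanged. Hence \eqref{K} is invariant. Using $n$ in place of $\lambda n$ four times contributes a factor $\lambda^{-4}$, and the volume form in $C$ contributes $\lambda^4$. The equality of the data therefore gives
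\[
\int\mathcal K(u)\sum_r r^4\big(f_r^{(1)}[\bJ]-f_r^{(2)}[\bJ]\big)(q,u)\,du=0 .
\]
Lemma \ref{inj} now gives \eqref{allmoments} for $m=0$.

Suppose next that \eqref{allmoments} holds for some $m$ and all $\bJ\in\mathcal S$. Fix $\bJ$ and $q\in\DD$. Let $G$ generate a beam from $U_0$ through $q$, with covector $\zeta$ and with $a(q)=n$ a real unit covector orthogonal to $\zeta$. Differentiate \eqref{allmoments} in the direction $\delta G$, taking real and imaginary parts separately. Evaluate at $q$ and let $h\to0$.

Under the conformal change, $Y_{\zeta\wedge n}$ is multiplied by $\lambda^{-2}$ and $\zeta(u)^{-1}$ by $\lambda$. So Lemma \ref{beam} gives $Y_{\zeta\wedge n}\nu=0$ on $\mathcal P_q$, where
\[
\nu=\sum_r r^{5+m}f^{(1)}_r[\bJ]-\lambda^{-m-1}\sum_r r^{5+m}f_r^{(2)}[\bJ].
\]
Along an orbit of $Y_{\zeta\wedge n}$, the function $\zeta(u)$ is a nonzero constant, and $n(u)$ changes at the rate $-\zeta(u)$. Every orbit therefore leaves the compact support of $\nu$. Hence $\nu=0$, which completes the induction.
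\end{proof}

\subsection{Recovery of the metric and the species}
Fix $\bJ$ and $(q,u)$. By \eqref{allmoments}, two finitely supported measures on $\mathbb R$ have the same moments. They are therefore equal:
\begin{equation}\label{atoms}
\sum_r r^4f_r^{(1)}[\bJ](q,u)\,\delta_r=\sum_r r^4f_r^{(2)}[\bJ](q,u)\,\delta_{r/\lambda(q)},
\end{equation}
where $\delta_r$ denotes the unit mass at $r$.

Take $\bJ=0$ in the setting of Theorem \ref{main}. Wherever plasma is present, \eqref{atoms} forces $\lambda(q)$ to lie in the finite set
\[
\{r'/r:\ r\in\mathcal R^{(1)},\ r'\in\mathcal R^{(2)}\}.
\]
These points are dense, $\lambda$ is continuous, and $\DD$ is connected. So $\lambda$ is constant. It equals $1$ on $U_0$, and hence everywhere. In the setting of either theorem, \eqref{atoms} now gives
\begin{equation}\label{samef}
f_r^{(1)}[\bJ]=f_r^{(2)}[\bJ]=:f_r[\bJ]\quad\text{over }\DD,\qquad r\neq0,\ \bJ\in\mathcal S .
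\end{equation}

\subsection{Recovery of the electromagnetic field}

\begin{lemma}\label{field}
We have $F^{(1)}=F^{(2)}$ at every point of $\DD$ where plasma is present.
\end{lemma}

\begin{proof}
Let $H[\bJ]=F^{(1)}[\bJ]-F^{(2)}[\bJ]$. By \eqref{maxwell} and \eqref{samef}, it solves the vacuum Maxwell equations in $\DD$. The difference $H[\bJ]-H[0]$ is supported in the future of a compact subset of the globally hyperbolic manifold $\DD$, so it vanishes. Thus $H[\bJ]=H$ does not depend on $\bJ$.

Subtracting the two Vlasov equations gives $Y_Hf_r[\bJ]=0$. Multiply by $u$ and integrate by parts to obtain
\begin{equation}\label{kerH}
H\,N(f_r[\bJ])=0\qquad\text{for all }\bJ\in\mathcal S .
\end{equation}
Suppose $f_r(q,\cdot)\not\equiv0$. Taking $\bJ=0$, we see that $\ker H(q)$ contains the time-like vector $N(f_r)$.

Now differentiate \eqref{kerH} at $\bJ=0$ in the direction of a beam through $q$, with covector $\zeta$ and real amplitude $n\perp\zeta$. Letting $h\to0$, we find that $\ker H(q)$ also contains
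\[
\int u\,\zeta(u)^{-1}Y_{\zeta\wedge n}f_r\,du=\Big(\int f_r\,du\Big)n-\Big(\int\frac{n(u)}{\zeta(u)}f_r\,du\Big)\zeta .
\]
Take two covectors $n$ that span $\zeta^\perp/\mathbb R\zeta$. They give two independent elements of $\ker H(q)$ in $\zeta^\perp$. This hyperplane contains no time-like vector, so $\dim\ker H(q)\geq3$. A two-form has even rank, and therefore $H(q)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $\Psi$ of Proposition \ref{conformal} is an isometry because $\lambda=1$. The distributions agree by \eqref{samef}. The fields agree on a dense set by Lemma \ref{field}, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{known}]
The first assertions are \eqref{samef} and Lemma \ref{field}. In the Minkowski case, choose inertial coordinates with $\DD=\{|x^0|+|x'|<T\}$ and $\mu$ on the time axis. The components of $H=F^{(1)}-F^{(2)}$ solve the constant coefficient wave equation in $\DD$. They vanish near the axis, because $L_V^{(1)}0=L_V^{(2)}0$. Holmgren's theorem \cite[Section 8.6]{Hormander}, applied across time-like hypersurfaces that sweep out the double cone, gives $H=0$ in $\DD$.
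\end{proof}

\end{document}
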